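\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\varkappa}
\newcommand{\z}{\mathbf z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}

\title[Spontaneous Activity of Stochastic Nerve Axons]{Spontaneous Activity of Long Stochastic Nerve Axons:\\ Nucleation, Polynuclear Growth and Tracy--Widom Fluctuations}
\author{Claude}
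\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H15, 60K35; Secondary 35K57, 60F10, 92C20}

\begin{document}

\begin{abstract}
We study the phase model of an excitable axon, a reaction diffusion equation on the line with a periodic bistable nonlinearity, driven by space-time white noise of small intensity $\eps$. Spontaneous action potentials are shown to arise at the points of an asymptotically Poisson process of rate $\Gamma_\eps=e^{-(E_*+o(1))/\eps}$, where $E_*$ is the energy of the critical nucleus. On the exponentially large scale $\Gamma_\eps^{-1/2}$ the solution converges to the polynuclear growth model. Consequently the spike count has cube-root fluctuations with a Tracy--Widom law in a diverging time window. The long-time firing rate at fixed $\eps$ is $(1+o(1))\sqrt{2c\Gamma_\eps}$, with $c$ the speed of an action potential. As applications we obtain explicit limits for the probabilities of spontaneous activity and of undisturbed transmission, and a proof of the kink gas description of the driven sine-Gordon equation due to B\"uttiker and Landauer.
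\end{abstract}

\maketitle

\section{Introduction}

Since the work of Hodgkin and Huxley \cite{HH}, an axon has been modelled by a cable equation for the membrane potential coupled to gating variables. Such a medium is excitable. A sufficiently strong local perturbation launches two action potentials, which run in opposite directions and disappear when they collide with another one. In thin axons, noise alone can supply the perturbation \cite{FL}. Sauer and Stannat \cite{SS1} proved well-posedness and convergence of finite differences for stochastic nerve axon equations. In \cite{SS2} they used their scheme to estimate the probabilities of spontaneous activity and propagation failure under space-time white noise, and approximated both by a linearization. This leaves open what the law of the spontaneous activity is.

We answer this question for small noise in the phase model of Ermentrout and Rinzel \cite{ER}. Here membrane potential and gating variables are replaced by the position $u$ on the excitation cycle, and
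\begin{equation}\label{eq:spde}
\partial_t u=\partial_{xx}u+f(u)+\sqrt{2\eps}\,\xi,\qquad t>0,\ x\in\R,
\end{equation}
with a $1$-periodic function $f$ and space-time white noise $\xi$. Every integer represents the resting state. An action potential is a front of speed $c$ between consecutive integers, so $u(t,x)$ counts the spikes that have passed $x$.

We prove that pairs of action potentials are created at an asymptotically Poisson set of space-time points, whose intensity $\Gamma_\eps$ obeys an Arrhenius law. On the scale $\Gamma_\eps^{-1/2}$ the solution converges to the polynuclear growth (PNG) model, an exactly solvable member of the Kardar--Parisi--Zhang class. For an axon initially at rest this gives
\[
u(t,x)\approx \nu_\eps t+\tfrac12(\nu_\eps t)^{1/3}\chi_{\mathrm{GOE}},\qquad \nu_\eps=\sqrt{2c\Gamma_\eps},
\]
in a diverging window of values of $\nu_\eps t$, where $\chi_{\mathrm{GOE}}$ has the GOE Tracy--Widom law. The spike train is thus far more regular than the Poisson process that drives it. We also show that $\nu_\eps$ is, up to a factor $1+o(1)$, the firing rate when $t\to\infty$ is taken first. Its activation energy is half that of a single nucleation.

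For $f$ of sine type, \eqref{eq:spde} is the overdamped driven sine-Gordon equation. Its description as a gas of kinks and the formula for $\nu_\eps$ were derived on physical grounds by B\"uttiker and Landauer \cite{BL}, see also \cite{BBLT}. Krug and Spohn \cite{KS} predicted the cube-root fluctuations, and Henry and Levine \cite{HL} studied wave nucleation in excitable media. Rigorous work on metastability for equations like \eqref{eq:spde} has concentrated on a fixed bounded interval: we refer to \cite{FJL} for large deviations, \cite{MOS} for the exponential law of exit times, \cite{BG}, \cite{Ba} for Eyring--Kramers formulas and \cite{La} for the sine-Gordon case. For lattice spin systems, \cite{BHS} treats the first nucleation in a large volume, and \cite{DS}, \cite{CM} determine the exponential order of the relaxation time in infinite volume. We are not aware of an earlier rigorous derivation of the PNG model, or of the formula for $\nu_\eps$, from a stochastic partial differential equation. The fluctuations of the PNG model itself are due to Baik and Rains \cite{BR} and Pr\"ahofer and Spohn \cite{PS}.

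The difficulty is that the relevant space-time region contains every fluctuation that is cheaper than a nucleation. Fronts must cross exponentially many of them without changing speed, and almost critical fluctuations must not linger. Borell's inequality \cite{Bo} reduces the noise on every box of subexponential size to a control of bounded action. Barriers in the manner of Fife and McLeod \cite{FM} then control the fronts. Lingering is excluded by a Liouville type lemma, whose proof uses localized energies as in Gallay and Slijep\v cevi\'c \cite{GS}. These arguments rely on the comparison principle. They do not cover the Hodgkin--Huxley or FitzHugh--Nagumo systems with explicit gating variables.

Section \ref{sec:setting} fixes the assumptions. In Section \ref{sec:nucl} we construct the nucleation process and prove Theorem \ref{thm:poisson} on its Poisson limit. Section \ref{sec:png} contains the main results, Theorem \ref{thm:png} on the scaling limit and Theorem \ref{thm:rate} on the firing rate. Two applications follow, and the appendix collects the Gaussian estimates.

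\section{Mathematical Setting and Assumptions}\label{sec:setting}

Constants $C$ may vary but never depend on $\eps$. The symbols $o$ and $O$ refer to $\eps\to0$. Distances in space-time are taken in the maximum norm, and $[x\pm d]$ stands for $[x-d,x+d]$.

\begin{assum}\label{as:f}
The function $f\in C^2(\R)$ is $1$-periodic. For some $a\in(0,1)$ we have $f<0$ on $(0,a)$ and $f>0$ on $(a,1)$. Moreover $f'(0)<0<f'(a)$ and $\int_0^1f>0$.
\end{assum}

Let $F(u)=-\int_0^uf$ and let $b\in(a,1)$ be its zero in $(0,1)$. Then $F\ge0$ on $(-\infty,b]$. Set
\[
\cE(w)=\int_\R\big(\tfrac12w_x^2+F(w)\big)dx,\qquad E(m)=2\int_0^m\sqrt{2F},\qquad E_*=E(b).
\]
The \emph{critical nucleus} is the even solution of $Q''+f(Q)=0$ with $Q(0)=b$. It decays at infinity and $\cE(Q)=E_*$. By \cite{FM}, a bistable nonlinearity has a strictly monotone travelling front whose speed has the sign of the integral of the nonlinearity. In particular there are $c>0$ and $\phi$ with
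\[
\phi''+c\phi'+f(\phi)=0,\qquad \phi'<0,\qquad \phi(-\infty)=1,\qquad\phi(\infty)=0.
\]
Put $\Lambda=1+\|f'\|_\infty$ and fix $\eta,\mu>0$ such that $f'\le-\mu$ on $[-5\eta,5\eta]$ and $b+5\eta<1$.

The white noise $\xi$ lives on $(0,\infty)\times\R$ and generates the filtration $(\mathcal F_t)$. For a bounded deterministic initial value, \eqref{eq:spde} has a unique mild solution. We work with a pathwise form of it. Let $K$ be the heat kernel multiplied by a function in $C_c^\infty((-1,1)^2)$ that equals $1$ near the origin. Then $K\in L^2(\R^2)$ and $(\partial_t-\partial_{xx})K=\delta_0-R$ with $R$ smooth. Both kernels are supported in $[0,1]\times[-1,1]$. For a \emph{control} $h\in L^2((0,\infty)\times\R)$, extended by zero, write
\[
\z[h]=(K*h,R*h),\qquad \cA(h)=\tfrac14\|h\|_{L^2}^2,\qquad\text{and set}\quad \z=(Z,Y)=\z[\sqrt{2\eps}\,\xi].
\]
The field $\z$ is continuous, has finite range of dependence and is stationary for $t\ge1$. The function $v=u-Z$ has the same initial value as $u$ and solves
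\begin{equation}\label{eq:v}
\partial_tv=\partial_{xx}v+f(v+Z)+Y.
\end{equation}
We also consider \eqref{eq:v} with other locally bounded pairs $(Z,Y)$, called \emph{inputs}. With $|\z|=|Z|+|Y|$, the reaction term differs from $f(v)$ by at most $\Lambda|\z|$. Integer shifts of solutions are solutions. If $\rho\in\R$ and
\begin{equation}\label{eq:V}
\partial_tV=\partial_{xx}V+f(V)+h+\rho,
\end{equation}
then $V-K*h$ solves \eqref{eq:v} with input $\z[h]+(0,\rho)$.

A set is \emph{$\gamma$-quiet} if the input is at most $\gamma$ in modulus on it. A closed unit lattice square is \emph{loud} if its intersection with the region under consideration is not quiet. The input is \emph{$(\gamma,J)$-sparse} on a region if it is bounded by $J$ there and at most $J$ squares are loud. Since $|\z[h](t,x)|\le C\|h\|_{L^2([t-1,t]\times[x\pm1])}$, the input $\z[h]$ is $(\gamma,J)$-sparse on the whole plane, with $J$ depending only on $\gamma$ and a bound for $\cA(h)$.

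\section{Nucleation of Action Potentials}\label{sec:nucl}

We first define nucleation events in terms of the noise alone. Let $\gamma_0>0$ and let $\theta=\theta_\eps$ be an integer with
\begin{equation}\label{eq:scales}
\theta\ge\eps^{-2},\quad \eps\log\theta\to0,\qquad\text{and put}\quad\lambda=\theta^2,\quad \ell=\lambda^7 .
\end{equation}
A function $w$ has a \emph{droplet} in a rectangle if $w\ge1-\eta$ on a segment $\{t\}\times I$ of length $1/\eps$ in it. For $p=(s,y)\in\Z^2$ with $s>\theta$, the \emph{test solution} $w_p$ solves \eqref{eq:v} on $[s,s+\lambda]\times\R$ with $w_p(s)=-2\eta$ and input $\z\,1_{\{|x-y|\le\lambda^2\}}$. We call $p$ a \emph{seed} if $[s-\theta,s]\times[y\pm\lambda^2]$ is $\gamma_0$-quiet and $w_p$ has a droplet in $[s,s+\lambda]\times[y\pm\lambda]$.

Tile the half plane by square blocks of side $\ell$. The \emph{core} of a block consists of its points at distance at least $2\lambda^2$ from its boundary, and a block is \emph{occupied} if its core contains a seed. Define
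\[
\Gamma_\eps=\ell^{-2}\,\PP(\text{a given block is occupied}),\qquad L=\sqrt{2c/\Gamma_\eps}.
\]
Let $\Pi_\eps$ be the image of the centres of the occupied blocks under $(t,x)\mapsto(ct/L,x/L)$.

\begin{thm}\label{thm:poisson}
Let $\gamma_0$ be given by \eqref{eq:gamma0} and $\theta$ by Lemma \ref{lem:decide}. Then the following holds as $\eps\to0$.
\begin{enumerate}
\item[(i)] $\eps\log\Gamma_\eps\to-E_*$.
\item[(ii)] $\Pi_\eps$ converges in law to a Poisson process $\Pi$ of intensity $2$ on $[0,\infty)\times\R$.
\item[(iii)] Fix $n$. With probability tending to one, every seed in $[0,nL]\times[-nL,nL]$ lies in a core, and any two of them in the same block are at distance at most $3\lambda^2$.
\end{enumerate}
\end{thm}

The next three subsections prepare the proof and provide the tools for Section \ref{sec:png}.

\subsection{Pathwise Estimates}

\begin{lem}\label{lem:local}
Let $\cQ=[s,t]\times[x\pm d]$, $M\ge1$ and $\delta\ge0$.
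\begin{enumerate}
\item[(i)] Let $v$ be a subsolution and $w$ a supersolution of \eqref{eq:v} on $\cQ$ with the same input. If $v-w\le M$ on $\cQ$ and $v-w\le\delta$ at time $s$, then
\[
(v-w)(t,x)\le\delta e^{\Lambda(t-s)}+2Me^{\Lambda(t-s)-d}.
\]
If $v+Z,\,w+Z\in[-5\eta,5\eta]$ wherever $v>w$, the first term can be replaced by $\delta e^{-\mu(t-s)}$.
\item[(ii)] Let $v$ be a solution with $|v|\le M$ and $(\gamma,J)$-sparse input on $\cQ$, where $\Lambda\gamma<\mu\eta$. If $k_1\le v(s,\cdot)\le k_2$ and $Me^{\Lambda(t-s)-d}\le1$, then $k_1-C\le v(t,x)\le k_2+C$, with $C$ depending only on $J$ and $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $g=(v-w)^+$ satisfies $g_t\le g_{xx}+(\Lambda-1)g$, and $g_t\le g_{xx}-\mu g$ in the second case. Compare it at $(t',x')$ with the sum of the first term, evaluated at $t'$, and $2Me^{\Lambda(t'-s)-d}\cosh(x'-x)$.

(ii) We may assume $|k_i|\le M$. Apply (i) with the spatially constant supersolution given by $w'=f(w)+\Lambda\sup_x|\z|$, $w(s)=k_2$. At quiet times $w$ cannot cross a level in $\Z+\eta$ upwards. The other times lie in $J$ unit intervals, in each of which $w$ gains at most $\|f\|_\infty+\Lambda J$. The lower bound is symmetric.
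\end{proof}

For $I=[x_1,x_2]$ and $r\in\R$ let $I^r=[x_1-r,x_2+r]$, which may be empty. A space-time set $\cG$ \emph{spreads} with speed $\sigma\in\R$, loss $C_1$ and threshold $\gamma$ if the following holds. Whenever $\{s\}\times I\subset\cG$, $|I|\ge2C_1$, and the trapezoid
\begin{equation}\label{eq:trap}
\{(t',x):s\le t'\le t,\ x\in I^{\sigma(t'-s)}\}
\end{equation}
is $\gamma$-quiet, we have $\{t\}\times I^{\sigma(t-s)-C_1}\subset\cG$. In the next lemma the hypotheses on $v$ are needed only on this trapezoid.

\begin{lem}\label{lem:front}
Let $v$ solve \eqref{eq:v} and let $q_0\in[\eta,2\eta]$.
\begin{enumerate}
\item[(i)] Let $\ka\in(0,\frac12]$ and $|v|\le M$. Then $\{v\ge-q_0\}$ spreads with speed $(1-\ka)c$, and $\{v\le q_0\}$ spreads with speed $-(1+\ka)c$. The threshold $\gamma(\ka)>0$ is independent of $M$, and the loss depends only on $\ka$ and $M$.
\item[(ii)] For $m'\in(a,b)$ there are $\sigma,C_1,\gamma>0$ such that $\{v\le q_0\}$ spreads with these parameters, provided that $v\le m'$ on the trapezoid.
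\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose $C_0\ge c/\eta$ such that $C_0|\phi'|\ge\Lambda+\mu$ wherever $\eta\le\phi\le1-\eta$. Put $\eta'=\ka c/C_0$ and $q(t)=\eta'+(q_0-\eta')e^{-\mu(t-s)}$. For $w=\phi(x-X(t))\pm q(t)$ with $X'=c\pm C_0q$ we find
\[
\pm\big(w_t-w_{xx}-f(w)\big)=q'+C_0q|\phi'|\pm\big(f(\phi)-f(\phi\pm q)\big)\ge q'+\mu q=\mu\eta'.
\]
Here we used $f'\le-\mu$ if $\phi$ is within $\eta$ of $0$ or $1$, and the choice of $C_0$ otherwise. Replace $\phi$ by a $C^2$-close function $\tilde\phi$ with values in $[0,1]$ which, after a translation, equals $1$ on $(-\infty,-r_0]$ and $0$ on $[0,\infty)$. The inequality persists with $\mu\eta'/2$. Hence $w$ is a supersolution, respectively a subsolution, wherever the input is at most $\gamma(\ka)=\mu\eta'/(2\Lambda)$. By periodicity of $f$, the same is true if $\tilde\phi$ is replaced by one of the staircases
\[
\Sigma_+(x)=\sum_{j\ge0}\tilde\phi(x+jr_0),\qquad \Sigma_-(x)=\sum_{j\ge1}\big(\tilde\phi(x-jr_0)-1\big).
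\]
They vanish on $[0,\infty)$ and $(-\infty,0]$, respectively.

We may take $I=[-x_0,x_0]$. Use the barriers
\[
\Sigma_+(-|x|-X(t))+q(t),\quad X(s)=-x_0+(M+1)r_0,
\]
and
\[
\Sigma_-(|x|-X(t))-q(t),\quad X(s)=x_0-(M+1)r_0.
\]
In the two cases,
\[
0\le\pm\big(X(t)-X(s)-(1\pm\ka)c(t-s)\big)\le2\eta C_0/\mu .
\]
So on the lateral boundary of \eqref{eq:trap} the first barrier is at least $M$ and the second is at most $-M$. Take $C_1=(M+1)r_0+2\eta C_0/\mu$. If $|I|\ge 2C_1$ and the target interval is nonempty, the two halves of each barrier stay separated up to time $t$. The comparison principle gives the claim, since $q\le q_0$.

(ii) Fix $m''\in(m',b)$. Choose $\hat f\in C^1[0,b]$ with $\hat f=f$ on $[0,m'']$, $0<\hat f\le f$ on $(m'',b)$, $\hat f(b)=0$ and $\hat f'(b)<0$. It is bistable and $\int_0^b\hat f<0$, so its front $\hat\phi$ from $b$ to $0$ has speed $\hat c<0$. Repeat the upper construction with a single truncated copy of $\hat\phi$, with $X'=\hat c+C_0q$ and $C_0\eta'=|\hat c|/2=:\sigma$. For large $C_0$ the barrier is a supersolution where it is below $m''$, and it can be placed so that it exceeds $m'$ on the lateral boundary. As $v\le m'$, this suffices for the comparison.
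\end{proof}

Sets that spread with positive speed recover from a bounded number of loud squares.

\begin{lem}\label{lem:heal}
Let $\cG$ spread with speed $\sigma>0$ and loss $C_1$, and let at most $J$ loud squares meet \eqref{eq:trap}. There is $C_2=C_2(\sigma,C_1,J)$ with the following property. If $\{s\}\times I\subset\cG$, $|I|\ge C_2$, $x\in I^{\sigma(t-s)-C_2}$ and $[s\vee(t-C_2),t]\times[x\pm C_2]$ is quiet, then $(t,x)\in\cG$.
\end{lem}

\begin{proof}
We claim that at each time $t'\le t$, the part of $I^{\sigma(t'-s)}$ outside $\cG$ is covered by $J+2$ intervals, called gaps, of bounded total length. Split $[s,t']$ into at most $2J+1$ periods, each either quiet or contained in one unit lattice interval. At the start of a period, add to the gaps the $(\sigma+1)$-neighbourhoods of the spatial projections of its loud squares. Then add all remaining intervals shorter than $2C_1$. If $C_2$ is large, some interval is left, and the spreading property applies to each such interval. During the period every gap, including the two at the ends, grows by at most $2C_1$. This proves the claim.

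Thus at any time, every point of $I^{\sigma(t'-s)}$ is within a bounded distance $C_3$ of an interval of length $2C_1$ in $\cG$. Let $C_4=(C_3+C_1)/\sigma$. If $t-s\ge C_4$, apply the spreading property to such an interval near $x$ at time $t-C_4$. Otherwise apply it to $[x\pm C_1]\subset I$ at time $s$.
\end{proof}

\subsection{The Energy Barrier}

The next lemma says that a control of action below $E_*$ cannot ignite the axon. It holds for all times and tolerates a constant forcing $\rho$, which will absorb uniformly small errors.

\begin{lem}\label{lem:energy}
Let $m\in(a,b)$ and $A<E(m)$. There are $\rho_0,\hat\gamma,C>0$ with the following property. Let $h$ vanish before time $s$, let $\cA(h)\le A$ and $|\rho|\le\rho_0$, and let $V$ solve \eqref{eq:V} on $[s,\infty)\times\R$ with $V(s)=0$. Then $-C\le V<m$. Moreover $|V-K*h|\le\eta$ at every $(t,x)$ such that $|\z[h]|\le\hat\gamma$ on $[t-C,t]\times[x\pm C]$.
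\end{lem}

\begin{proof}
Let $\bar V'=f(\bar V)+\rho$, $\bar V(s)=0$. For small $\rho_0$ we have $|\bar V|\le\rho_0/\mu\le\eta$. The difference $W=V-\bar V$ is continuous in time with values in $H^1(\R)$. Let $t_1\le\infty$ be the first time at which $\sup_xV=m$.

Put $m'=(m+b)/2$. Choose $\hat\gamma$ such that $2\hat\gamma$ is smaller than $\eta$, $m'-m$, $\mu\eta/\Lambda$, $\gamma(\frac12)$ and the threshold in Lemma \ref{lem:front}(ii). Require $\rho_0\le\hat\gamma$. The input of $V-K*h$ is $(2\hat\gamma,J)$-sparse, so $|V|\le C$ by Lemma \ref{lem:local}(ii). Up to time $t_1$ we have $V-K*h\le m'$ at quiet points. Lemmas \ref{lem:front} and \ref{lem:heal} therefore prove the last assertion for $t\le t_1$. It remains to show $t_1=\infty$.

On $[s,t_1]\times\R$ we now know that $|V|\le2\eta$ outside a set of measure at most $C$. Testing $W_t=W_{xx}+f(V)-f(\bar V)+h$ with $W$ gives
\[
\tfrac12\tfrac{d}{dt}\|W\|_2^2\le-\mu\|W\|_2^2+C\,\big|\{|V(t,\cdot)|>2\eta\}\big|+\|h\|_2\|W\|_2 .
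\]
Hence $\int_s^{t_1}\|W\|_2^2\,dt\le C$, uniformly in $t_1$ and $\rho$. Write $W_t=W_{xx}+f(W)+h+g$, where $|g|\le\|f''\|_\infty|\bar V||W|$. Then $\|g\|_{L^2([s,t_1]\times\R)}\le C\rho_0$ and
\[
\tfrac{d}{dt}\cE(W)=-\big\langle W_{xx}+f(W),\,W_{xx}+f(W)+h+g\big\rangle\le\tfrac14\|h+g\|_2^2 .
\]
Suppose that $t_1<\infty$. For small $\rho_0$ we have $W(t_1)\le b$, so $\frac12W_x^2+F(W)\ge\sqrt{2F(W)}\,|W_x|$. It follows that
\[
E(m-\rho_0/\mu)\le\cE(W(t_1))\le(\sqrt A+C\rho_0)^2,
\]
which is false for small $\rho_0$.
\end{proof}

From now on $m\in(a,b)$ is fixed with $E(m)>\frac34E_*$, and $\hat\gamma$ is the constant belonging to this $m$ and $A=\frac34E_*$. We set
\begin{equation}\label{eq:gamma0}
\gamma_0=\hat\gamma/2 .
\end{equation}
By construction $4\gamma_0<\min\{\eta,\mu\eta/\Lambda,\gamma(\frac12)\}$. Any input within $\gamma_0/2$ of some $\z[h]$ with $\cA(h)\le\frac32E_*$ is $(\gamma_0,J_0)$-sparse for a fixed $J_0$. By Lemma \ref{lem:local}(ii), test solutions with $(\gamma_0,J_0)$-sparse input are bounded in modulus by a fixed constant $M_1\ge1$.

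\subsection{Ignition or Extinction}

Let $\cS$ be the set of solutions of $\psi''+f(\psi)=0$ on $\R$ with $0\le\psi\le M_1$ and $\psi(0)\ge\eta$. It is compact for locally uniform convergence.

\begin{lem}\label{lem:ignite}
Let $\psi\in\cS$ and let $h$ be a positive multiple of $1_{[0,1]^2}$. The solution of \eqref{eq:V} with $\rho=0$ and $V(0)=\psi$ satisfies $\liminf_{t\to\infty}V\ge1$ locally uniformly in $x$.
\end{lem}

\begin{proof}
Consider any bounded equilibrium $\psi\ge0$, $\psi\not\equiv0$. Since $\frac12\psi'^2-F(\psi)$ is constant, $F(\inf\psi)=F(\sup\psi)$, and $F$ is at least this value in between. Hence either $\psi\ge1$, or $\inf\psi\le a\le\sup\psi\le b$. In the second case $\psi$ is the constant $a$, a periodic solution or a translate of $Q$. It attains its supremum, and among these equilibria a larger supremum forces a smaller infimum. So no two of them are strictly ordered.

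If $\psi\ge1$ there is nothing to prove. Otherwise $\partial_{xx}+f'(\psi)$ has a positive principal Dirichlet eigenvalue on a large interval. Indeed, either $\psi\equiv a$ and $f'(a)>0$, or $\psi'$ is a sign-changing element of the kernel that is periodic or in $L^2$. Let $e_1\ge0$ be the eigenfunction, extended by zero. For small $\delta$, the function $\psi+\delta e_1$ is a stationary subsolution below $1$, and it lies below $V(1)$ by the strong maximum principle. The solution without control issued from it increases to an equilibrium $\tilde\psi$ with $\psi<\tilde\psi\le1$. By the first paragraph, $\tilde\psi\equiv1$.
\end{proof}

\begin{lem}\label{lem:liouville}
Let $U_t=U_{xx}+f(U)$ on $\R^2$ with $-2\eta\le U\le M_1$ and $U(0,0)\ge\eta$. Then there are $t_n\in\Z$ and $x_n\in\R$ such that $U(t_n,x_n+\cdot)$ converges locally uniformly to an element of $\cS$.
\end{lem}

\begin{proof}
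Comparison with spatially constant solutions, started arbitrarily early, gives $U\ge0$. Suppose that for each $n$ there is a point with $U(t_n,x_n)\ge\eta$ and $\int_{[x_n\pm n]}U_t(t_n,x)^2dx\le1/n$. By parabolic compactness, a subsequence of the translates converges to a solution which equals some $\psi\in\cS$ at all times $t\ge0$. Rounding $t_n$ up proves the lemma in this case.

Otherwise there is $n$ such that
\begin{equation}\label{eq:diss}
1_{\{U\ge\eta\}}(t,x)\le n\int_{[x\pm n]}U_t(t,y)^2dy\qquad\text{for all }(t,x).
\end{equation}
Let $\omega=e^{-\delta(|t|+|x|)}$. The constants below do not depend on the small number $\delta$. Test the equation with $\omega U$ and use $-Uf(U)\ge\mu U^2-C1_{\{U\ge\eta\}}$ and \eqref{eq:diss}. This yields
\[
\iint\omega(U^2+U_x^2)\le C\iint\omega1_{\{U\ge\eta\}}\le C\iint\omega U_t^2 .
\]
Testing with $\omega U_t$ and using $|F(U)|\le CU^2$ yields
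\[
\iint\omega U_t^2=\iint\omega_t\big(\tfrac12U_x^2+F(U)\big)-\iint\omega_xU_xU_t\le C\delta\iint\omega(U^2+U_x^2+U_t^2).
\]
For small $\delta$ the two estimates force $U\equiv0$, a contradiction.
\end{proof}

Activity that persists thus comes repeatedly close to states which can be ignited at arbitrarily small cost. This leads to the following dichotomy.

\begin{lem}\label{lem:decide}
There is a choice of $\theta$ satisfying \eqref{eq:scales} such that the following holds for small $\eps$. Let $(s,y)\in\Z^2$, $s\ge0$, and let $w$ be an adapted solution of \eqref{eq:v} with input $\z$ on $\cQ=[s,s+\theta]\times[y\pm\theta^2]$. Then the probability that the following three events all occur is at most $\exp(-\eps^{-2})$.
\begin{enumerate}
\item[(a)] $\cQ$ is $\gamma_0$-quiet and $-2\eta\le w\le M_1$ on $\cQ$.
\item[(b)] $w$ has no droplet in $\cQ$.
\item[(c)] $w(s+\theta,x)>\eta$ for some $x\in[y\pm1]$.
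\end{enumerate}
\end{lem}

\begin{proof}
We show that for each small $\alpha>0$ the bound holds for $\eps<\eps(\alpha)$ and all integers $\theta\ge e^{3\alpha/\eps}$. The lemma then follows with $\theta=\lceil e^{3\alpha_\eps/\eps}+\eps^{-2}\rceil$, where $\alpha_\eps\to0$ slowly.

Let $h$ be the positive multiple of $1_{[0,1]^2}$ with $\cA(h)=\alpha$. Let $C_1$ be the loss in Lemma \ref{lem:front}(i) for $\ka=\frac12$ and $M=M_1+1$. By Lemma \ref{lem:ignite}, compactness of $\cS$, continuous dependence on the data and Lemma \ref{lem:local}(i), there are an integer $T_1$ and a small $\gamma_1>0$ with the following property. Let $\tilde w$ be a solution on $[0,T_1]\times[-T_1,T_1]$ with $|\tilde w|\le M_1+2$ and input within $\gamma_1$ of $\z[h]$. If $\tilde w(0)\ge\psi-\gamma_1$ for some $\psi\in\cS$, then $\tilde w\ge1-\eta$ on $[-C_1,C_1]$ at some time in $[1,T_1]$.

Call an integer $t\in[s,s+\theta/2]$ \emph{critical} if there are $x\in[y\pm\theta^2/2]$ and $\psi\in\cS$ with
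\[
(w+Z)(t,x+\cdot)\ge\psi-\gamma_1\quad\text{on }[-T_1,T_1].
\]
This event and the least such $x$ are $\mathcal F_t$-measurable.

\smallskip\noindent\textbf{Many critical times:}
Let $\z^t=(Z^t,Y^t)$ be built from $\xi1_{(t,\infty)}$ instead of $\xi$. After time $t$, the function $\tilde w=w+Z-Z^t$ solves \eqref{eq:v} with input $\z^t$. It equals $w+Z$ at time $t$ and equals $w$ from time $t+1$ on. Call a critical time a success if $\z^t(t+\cdot,x+\cdot)$ is within $\gamma_1$ of $\z[h]$ on $[0,T_1]\times[-T_1,T_1]$. This event is in $\mathcal F_{t+T_1}$, and its probability given $\mathcal F_t$ is at least $\frac12e^{-\alpha/\eps}$ by Lemma \ref{lem:gauss}(ii).

Under (a), a success produces an interval of length $2C_1$ on which $w\ge1-\eta$. By Lemma \ref{lem:front}(i) it grows to a droplet within time $1/(c\eps)$. Examine successive critical times that are at least $T_1$ apart. The probability that (a) and (b) hold and there are at least $\sqrt\theta$ critical times is then at most
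\[
\big(1-\tfrac12e^{-\alpha/\eps}\big)^{\lfloor\sqrt\theta/T_1\rfloor}\le\exp\big(-e^{\alpha/(2\eps)}/(4T_1)\big).
\]

\smallskip\noindent\textbf{Few critical times:}
There are an integer $T_2$ and $\gamma_2>0$ such that the following holds under (a). If $t\in\Z$, $w(t,x)>\eta$, and the square of radius $T_2$ around $(t,x)$ is a $\gamma_2$-quiet subset of $[s,s+\theta/2]\times[y\pm\theta^2/2]$, then some critical time lies within $T_2$ of $t$. Indeed, counterexamples with $T_2\to\infty$ and $\gamma_2\to0$ would converge along a subsequence to a solution contradicting Lemma \ref{lem:liouville}.

Assume (a) and (c). Apply Lemma \ref{lem:front}(i) to $\{w\le\eta\}$ over unit time steps. Going backwards, we obtain points $x_t$, $t=s,\dots,s+\theta$, with $w(t,x_t)>\eta$, $|x_t-x_{t+1}|\le C$ and $|x_{s+\theta}-y|\le1$. If there are fewer than $\sqrt\theta$ critical times, at least $\theta/4$ of the squares of radius $T_2+1$ around $(t,\lfloor x_t\rfloor)$ are not $\gamma_2$-quiet. Among them we can select $\theta/C'$ that depend on disjoint parts of the noise, where $C'=C'(T_2)$. There are at most $C^\theta$ choices of the integer path and the selection. Each square fails to be quiet with probability $o(1)$. So this case has probability at most $C^\theta o(1)^{\theta/C'}\le e^{-\theta}$.
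\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}

Let $\rho_\eps\to0$ be as in Lemma \ref{lem:gauss}. A rectangle is \emph{$A$-regular} if $|\z-\z[h]|\le\rho_\eps$ on it for some control with $\cA(h)\le A$. On such a rectangle,
\begin{equation}\label{eq:subsuper}
\begin{gathered}
\text{a solution with input $\z$ is a subsolution for the input }\z[h]+(0,\Lambda\rho_\eps)\\
\text{and a supersolution for the input }\z[h]-(0,\Lambda\rho_\eps).
\end{gathered}
\end{equation}
The probability $\pi$ that $p=(s,y)$ is a seed does not depend on $p$. We first show that $\eps\log\pi\to-E_*$.

\smallskip\noindent\textbf{Upper bound:}
Let $A<E(\tilde m)$ with $\tilde m\in(a,b)$. Suppose that $p$ is a seed and that $[s-\theta,s+\lambda]\times[y\pm\lambda^2]$ is $A$-regular with control $h$. Let $V$ be as in Lemma \ref{lem:energy}, with control $h1_{(s,\infty)}$ and $\rho=\Lambda\rho_\eps$. At time $s$ we have $w_p+K*h\le-2\eta+\gamma_0+\rho_\eps\le V$ on $[y\pm\lambda^2]$. By \eqref{eq:subsuper} and Lemma \ref{lem:local}, $w_p+K*h\le\tilde m+o(1)$ on $[s,s+\lambda]\times[y\pm\lambda]$. But a droplet contains points where $|K*h|\le\eta$, and $1-2\eta>b$. This contradiction and Lemma \ref{lem:gauss}(iii) give $\pi\le e^{-A/\eps}$ for each $A<E_*$ and small $\eps$.

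\smallskip\noindent\textbf{Lower bound:}
For $\delta>0$, the function $g_0=Q(|\cdot|+\delta)$ is a stationary supersolution with $\cE(g_0)<E_*$. The solution $g$ of $g_t=g_{xx}+f(g)$ issued from it decreases to a nonnegative equilibrium which decays at infinity and has maximum below $b$, hence to $0$. The convergence holds in $L^2$, and by smoothing in $H^2$. For large $T$ we concatenate three paths,
\[
tg(T)\ \ (0\le t\le1),\qquad g(T-t)\ \ (0\le t\le T),\qquad Q+(1-t)e^{t\partial_{xx}}(g_0-Q)\ \ (0\le t\le1).
\]
They solve \eqref{eq:V} with $\rho=0$ and controls of action $O(\|g(T)\|_{H^2}^2)$, $\cE(g_0)-\cE(g(T))$ and $O(\|g_0-Q\|_2^2)$, respectively. Finally we apply Lemma \ref{lem:ignite} to $Q$. For each $A>E_*$ this produces a control $h$, supported in a bounded time interval and with $\cA(h)\le A$, for which the solution $V$ issued from $0$ satisfies $\liminf V\ge1$.

Translate $h$ by $(s+\theta,y)$. By Lemma \ref{lem:gauss}(ii), with probability at least $\frac12e^{-A/\eps}$ we have $|\z-\z[h]|\le\rho_\eps$ on $[s-\theta,s+\lambda]\times[y\pm\lambda^2]$. On this event $w_p(s+\theta)=o(1)$ uniformly. Hence, after a further bounded time, the control has ended and $w_p\ge1-\eta$ on an interval of length $2C_1$. This interval grows to a droplet by Lemma \ref{lem:front}(i), so $p$ is a seed.

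\smallskip\noindent\textbf{Poisson limit:}
Whether $p$ is a seed depends only on the noise within distance $\lambda^2+1$ of $p$. Thus blocks are occupied independently, each with probability $\bar\pi=\Gamma_\eps\ell^2$. Using a sublattice of the core of mesh $4\lambda^2$ and $\pi\ell^2\to0$, we get
\[
C^{-1}\pi\ell^2\lambda^{-4}\le\bar\pi\le\pi\ell^2 .
\]
This proves (i). A rescaled block has area $c\ell^2/L^2=\bar\pi/2\to0$, which proves (ii). The region in (iii) meets $O(1/\bar\pi)$ blocks. A block has a seed outside its core with probability at most $C\ell\lambda^2\pi\le C\bar\pi/\lambda$. It has two seeds more than $3\lambda^2$ apart with probability at most $C\ell^4\pi^2=o(\bar\pi)$. A union bound proves (iii). \qed

\section{Approximation by Polynuclear Growth}\label{sec:png}

We allow finitely many action potentials to be present initially.

\begin{assum}\label{as:init}
$u(0,x)=H_0(x/L)$, where $H_0:\R\to\Z$ is right-continuous with finitely many jumps.
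\end{assum}

For $\sigma>0$ write $(\tau',y')\preceq(\tau,y)$ if $|y-y'|\le\sigma(\tau-\tau')$. For a locally finite set $P$ in the half plane define
\[
H_\sigma(\tau,y;P)=\max\big\{H_0(y_0)+j:\ (0,y_0)\preceq p_1\preceq\dots\preceq p_j\preceq(\tau,y)\big\},
\]
where the maximum is over $y_0\in\R$, $j\ge0$ and distinct $p_1,\dots,p_j\in P$. The PNG model is $H=H_1(\cdot\,;\Pi)$. Each point of $\Pi$ creates two unit steps which move apart with speed one, and steps annihilate when they meet.

\begin{thm}\label{thm:png}
Let Assumptions \ref{as:f} and \ref{as:init} hold and put $u_\eps(\tau,y)=u(\tau L/c,yL)$. Let $\tau>0$, let neither of $y\pm\tau$ be a jump of $H_0$, and let $(\tau_\eps,y_\eps)\to(\tau,y)$. Then
\[
u_\eps(\tau_\eps,y_\eps)-H_1(\tau,y;\Pi_\eps)\to0\quad\text{in probability}.
\]
In particular, at such points the finite-dimensional distributions of $u_\eps$ converge to those of the PNG model. Moreover, the supremum of $|u_\eps|$ over any compact set is tight as $\eps\to0$.
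\end{thm}

For $H_0=0$ it is known \cite{BR}, \cite{PS} that
\begin{equation}\label{eq:TW}
\lim_{\tau\to\infty}\PP\big(H(\tau,0)\le2\tau+2^{-2/3}\tau^{1/3}r\big)=F_{\mathrm{GOE}}(r),\qquad r\in\R,
\end{equation}
where $F_{\mathrm{GOE}}$ is the GOE Tracy--Widom distribution function. By Theorem \ref{thm:png}, the L\'evy distance between the laws of $u_\eps(\tau,0)$ and $H(\tau,0)$ tends to zero locally uniformly in $\tau>0$. Put $\nu_\eps=\sqrt{2c\Gamma_\eps}=2c/L$. A diagonal argument gives the following.

\begin{cor}\label{cor:TW}
Let $u(0)=0$. There is $n_\eps\to\infty$ such that, whenever $\nu_\eps t_\eps\to\infty$ and $\nu_\eps t_\eps\le n_\eps$,
\[
\PP\Big(u(t_\eps,x)\le\nu_\eps t_\eps+\tfrac12(\nu_\eps t_\eps)^{1/3}r\Big)\to F_{\mathrm{GOE}}(r)\qquad\text{for all }x,r\in\R.
\]
\end{cor}

\begin{rem}
The proof gives no explicit growth rate for $n_\eps$, and we do not claim Tracy--Widom fluctuations at fixed $\eps$. Nor do we compute the subexponential prefactor of $\Gamma_\eps$. Up to a factor $1+o(1)$, however, $\Gamma_\eps$ does not depend on the choices made in Section \ref{sec:nucl}, since for $H_0=0$ it is characterized by $\PP(u_\eps(1,0)<\frac12)\to e^{-2}$.
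\end{rem}

For the firing rate, the limit $t\to\infty$ can be taken at fixed noise intensity.

\begin{thm}\label{thm:rate}
Let $u(0)=0$. For every $\delta>0$ there is $\eps_0>0$ such that for all $\eps<\eps_0$ and $x\in\R$,
\[
\limsup_{t\to\infty}\Big|\frac{u(t,x)}{t\sqrt{2c\Gamma_\eps}}-1\Big|\le\delta\quad\PP\text{-a.s.}
\]
\end{thm}

\subsection{Estimates on Boxes of Subexponential Size}

Fix a large $n$. From now on $v=u-Z$, and all points considered lie in $[0,nL]\times[-nL,nL]$. Recall that $L=e^{(E_*/2+o(1))/\eps}$. With probability tending to one, the following holds in this region.
\begin{enumerate}
\item[(G1)] Every rectangle with sides at most $\ell^2/2$ is $\frac32E_*$-regular, and is $\frac34E_*$-regular if it touches $\{t=0\}$.
\item[(G2)] For no $p=(s,y)$ and no integer $s'\in[s,s+\lambda-\theta]$ does $w_p$ satisfy (a)--(c) of Lemma \ref{lem:decide} on $[s',s'+\theta]\times[y\pm\lambda]$.
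\item[(G3)] $|v|\le e^\theta$, and the conclusion of Theorem \ref{thm:poisson}(iii) holds.
\end{enumerate}
For (G1), cover the region by $O(L^2)$ overlapping squares of side $\ell^2$, of which $O(L)$ touch $\{t=0\}$, and use Lemma \ref{lem:gauss}(iii). For (G2) use Lemma \ref{lem:decide} and a union bound. The bound in (G3) follows from Lemma \ref{lem:crude}. We work on this event, with $\eps$ small.

Fix $\ka\in(0,\frac14)$ and put $\gamma=\min\{\gamma(\ka),\gamma_0\}$ and $D=100\Lambda(1+c)$. By (G1), the input is $(\gamma,J)$-sparse on every rectangle with sides $O(\ell)$, where $J=J(\ka)$. A point $(t,x)$ is \emph{calm} if $t\ge\ell$ and $[t-\lambda,t]\times[x\pm D\ell]$ is $\gamma$-quiet. If $t>3\ell$, a \emph{base time} for $(t,x)$ is an integer $s\in[t-2\ell,t-\ell]$ such that $[s\pm\lambda]\times[x\pm2D\ell]$ is $\gamma$-quiet. All but $O(\lambda)$ integers in this range are base times, and then all points of $\{s\}\times[x\pm D\ell]$ are calm.

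\begin{lem}\label{lem:step}
Let $(t,x)$ be calm.
\begin{enumerate}
\item[(i)] If $t\le3\ell$, then $\min u(0,\cdot)-2\eta\le v(t,x)\le\max u(0,\cdot)+2\eta$, with extrema over $[x\pm D\ell]$.
\end{enumerate}
Now let $s$ be a base time, $k\in\Z$, and $|v(s,\cdot)-k|\le M$ on $[x\pm D\ell]$. For $\eps<\eps(\ka,M)$:
\begin{enumerate}
\item[(ii)] If $v(s,\cdot)\le k+2\eta$ on $[x\pm D\ell]$, then $v(t,x)\le k+1+2\eta$.
\item[(iii)] If $v(s,\cdot)\le k+2\eta$ on $[x\pm(1+2\ka)c(t-s)]$ and $\cB=[s,t]\times[x\pm D\ell]$ contains no seed, then $v(t,x)\le k+2\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By (G1) we have a control $h$ of action at most $\frac34E_*$. Compare $v$ with integer shifts of $V-K*h$ from Lemma \ref{lem:energy}, for $s=0$ and $\rho=\pm\Lambda\rho_\eps$, using \eqref{eq:subsuper} and Lemma \ref{lem:local}(i).

For (ii) and (iii) we may assume $k=0$. By (G3) and Lemma \ref{lem:local}(ii), $|v|\le M+C$ on $[s,t]\times[x\pm D\ell/2]$. Each comparison in the proof of (ii) shortens this spatial interval by at most $3\Lambda\ell$ at each end, which the choice of $D$ allows.

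\smallskip
(ii) Let $h$ be a control for $\cB$ with $\cA(h)\le\frac32E_*$. Let $t_*$ be the largest time in $[s,t-\lambda]$ with $\cA(h1_{(s,t_*)})\le\frac34E_*$. We claim that
\begin{equation}\label{eq:half}
v+K*h\le1-\eta\quad\text{at time }t_* .
\end{equation}
Up to time $s+\lambda$ we have $v\le2\eta$ by Lemma \ref{lem:front}, and $|K*h|\le\eta$. This settles the case $t_*\le s+\lambda$. Otherwise let $V$ be as in Lemma \ref{lem:energy}, with control $h1_{(s,t_*)}$ and $\rho=\Lambda(\rho_\eps+\eps)$, and put $w=V-K*h$. Up to time $s+\lambda$ its input is $2\gamma_0$-quiet, so $w\ge-\eta$. The second part of Lemma \ref{lem:local}(i) gives $v\le w+\eps$ at time $s+\lambda$. Since $w+\eps$ is a supersolution for the input $\z[h]+(0,\Lambda\rho_\eps)$, we get $v\le w+o(1)$ at time $t_*$. As $V<m$, \eqref{eq:half} follows.

If $t_*=t-\lambda$, then $v(t_*,\cdot)\le1$, and Lemma \ref{lem:front} yields $v(t,x)\le1+\eta$. Otherwise $\cA(h1_{(t_*,\infty)})\le\frac34E_*$. Let $\tilde V$ be the solution in Lemma \ref{lem:energy} started at $t_*$ with this control and $\rho=\Lambda\rho_\eps$. Since $(t,x)$ is calm,
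\[
v(t,x)\le1+(\tilde V-K*h)(t,x)+o(1)\le1+\eta+o(1).
\]

\smallskip
(iii) Fix an integer $B$ with $\mu B\ge3\Lambda+1$. The loud squares of $\cB$ have at most $J$ starting times, all in $[s+\lambda-1,t-\lambda]$. Put $g_i=\theta((B+5)J)^i$. For some $i\le J$, no difference of consecutive starting times lies in $(g_i,g_{i+1})$. With $r=Jg_i$ we obtain $\theta\le r\le C\theta$ and integers $t_1<\dots<t_j$, $j\le J$, such that $t_{i+1}-t_i\ge(B+5)r$ and all loud times lie in $\bigcup_i[t_i,t_i+r]$. Set $s_i=t_i-Br$ and $e_i=t_i+3r$. The intervals $[s_i-\theta,e_i]$ are disjoint, lie in $[s,t]$ and are shorter than $\lambda$.

We claim that for integers $y\in[x\pm D\ell/4]$,
\begin{equation}\label{eq:pass}
v(s_i,\cdot)\le2\eta\ \text{ on }[y\pm\lambda^2]\quad\Longrightarrow\quad v(e_i,\cdot)\le2\eta\ \text{ on }[y\pm1].
\end{equation}
Let $w=w_{(s_i,y)}$. The point $(s_i,y)$ is not a seed although it satisfies the quietness condition, so $w$ has no droplet in $[s_i,s_i+\lambda]\times[y\pm\lambda]$. We have $|w|\le M_1$. By Lemmas \ref{lem:front} and \ref{lem:heal}, $w\ge-2\eta$ during $[s_i,t_i]$ and during $[e_i-\theta,e_i]$. Hence (G2) gives $w(e_i,\cdot)\le\eta$ on $[y\pm1]$.

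By Lemma \ref{lem:front}, $v\le2\eta$ on $[s_i,t_i]\times[y\pm\lambda^2/2]$. Apply the second part of Lemma \ref{lem:local}(i) on $[s_i,t_i]$ and the first part on $[t_i,e_i]$. On $[y\pm1]$ this gives
\[
(v-w)(e_i,\cdot)\le\big(4\eta e^{-\mu Br}+e^{-\lambda}\big)e^{3\Lambda r}+e^{-\lambda}=o(1),
\]
which proves \eqref{eq:pass}.

Outside the periods $[s_i,e_i]$ we use Lemma \ref{lem:front}(i). Altogether, each end of the interval on which $v\le2\eta$ is known moves inwards by at most $(1+\ka)c(t-s)+O(\lambda^2)$. Since $t-s\ge\ell$, the interval still contains $x$ at time $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:png}}

Put $H^\pm(\tau,y)=H_{1\pm3\ka}(\tau\pm\ka,y;\Pi_\eps)$, with the convention $H^-=\min H_0$ for $\tau\le\ka$.

\begin{prop}\label{prop:sandwich}
Fix $\ka\in(0,\frac14)$ and a compact set $\mathcal K\subset[0,\infty)\times\R$. With probability tending to one, the following holds for all $(\tau,y)\in\mathcal K$. At every calm point within distance $\ell^2$ of $(\tau L/c,yL)$,
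\begin{equation}\label{eq:sand}
H^-(\tau,y)-2\eta\le v\le H^+(\tau,y)+2\eta .
\end{equation}
Moreover $H^--C\le u_\eps\le H^++C$ on $\mathcal K$, where $C$ is independent of $\ka$ and $\mathcal K$.
\end{prop}

\begin{proof}
We work in a triangle $\{t\ge0,\ |x|\le D(n'L-t)\}$ with $n'$ large in terms of $\mathcal K$, and impose (G1)--(G3) with a still larger $n$. The triangle is preserved when $(t,x)$ is replaced by a point of $\{s\}\times[x\pm D\ell]$ with $s$ a base time. The seeds of an occupied block form a \emph{cluster}. By Theorem \ref{thm:poisson} we may assume, outside an event of arbitrarily small probability, that there are at most $n_0$ clusters and that their times differ from each other and from $0$ by at least $L/n_0$. Here $n_0$ is a large constant. We use only base times at distance more than $3\lambda^2$ from all seed times, which excludes $O(\lambda^2)$ integers.

\smallskip\noindent\textbf{Upper bound:}
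Let $(t,x)$ be calm. Assume for now that $|v|\le\|H_0\|_\infty+n_0+1$ at all calm points of the triangle up to time $t-\ell$. Suppose that $v(t,x)>k+2\eta$ for an integer $k$ with $|k|\le\|H_0\|_\infty+n_0$. If $t>3\ell$, choose a base time $s$. If $\cB$ contains no seed, Lemma \ref{lem:step}(iii) gives a calm point $(s,x')$ with
\[
|x'-x|\le(1+2\ka)c(t-s),\qquad v(s,x')>k+2\eta.
\]
Otherwise Lemma \ref{lem:step}(ii) gives a calm point with $|x'-x|\le D\ell$ and $v(s,x')>k-1+2\eta$.

Repeat this until the time is at most $3\ell$, and let $j$ be the number of steps of the second kind. No base time cuts a cluster, so different steps meet different clusters, and $j\le n_0$. By Lemma \ref{lem:step}(i), $u(0,\cdot)\ge k-j+1$ somewhere within $O(\ell)$ of the last point. In particular $k<\|H_0\|_\infty+n_0$, so $v(t,x)\le\|H_0\|_\infty+n_0+2\eta$.

The bound $v\ge\min H_0-2\eta$ holds at calm points up to time $3\ell$. It passes from a base time to $(t,x)$ by Lemmas \ref{lem:local}(ii) and \ref{lem:heal}. Induction on $\lfloor t/\ell\rfloor$ therefore justifies the assumed bound at all calm points. By Lemma \ref{lem:local}(ii), $v$ is then bounded in the whole triangle, uniformly in $\eps$.

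The path just constructed has speed at most $(1+2\ka)c$, up to a total displacement $O(\ell)$, and passes within $O(\ell)$ of $j$ different clusters. Since $\ell=o(L)$ and the cluster times are separated, these clusters form an admissible chain in the definition of $H^+(\tau,y)$. Hence $H^+(\tau,y)\ge k+1$. Taking $k=H^+(\tau,y)$ proves the upper bound in \eqref{eq:sand}.

\smallskip\noindent\textbf{Lower bound:}
Call $(s,x')$ a \emph{$k$-patch} if $v(s,\cdot)\ge k-2\eta$ on an interval of length $1/\eps$ containing $x'$. Let $(s,x')$ be a $k$-patch, $t-s\ge\ell$ and $|x-x'|\le(1-2\ka)c(t-s)$. We claim that
\begin{equation}\label{eq:patch}
v(t,x)\ge k-2\eta\quad\text{if }[t-\theta,t]\times[x\pm\theta]\text{ is $\gamma_0$-quiet}.
\end{equation}
Divide the segment from $(s,x')$ to $(t,x)$ into pieces of duration between $\ell$ and $2\ell$. Move each endpoint except $(s,x')$ backwards in time by an amount in $[\lambda,2\lambda]$, so that the square of radius $\theta$ around it becomes $\gamma$-quiet. This is possible by sparseness. By Lemma \ref{lem:heal} with speed $(1-\ka)c$, the moved points are successively $k$-patches. The last of them lies directly before $(t,x)$ in time. A final application of Lemma \ref{lem:heal}, with speed $c/2$ and threshold $\gamma_0$, proves \eqref{eq:patch}.

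For $\tau\le\ka$ the lower bound has already been shown. For $\tau>\ka$ take a chain realizing $H^-(\tau,y)$. Its initial point is a $k$-patch with $k=H_0(y_0)$. Let $p=(s,x')$ be a seed in the first cluster of the chain. By the quietness condition for seeds, \eqref{eq:patch} gives $v(s,\cdot)\ge k-2\eta=k+w_p(s,\cdot)$ on $[x'\pm\lambda^2/2]$. By Lemma \ref{lem:local}(i), $v\ge k+w_p-o(1)$ on $[s,s+\lambda]\times[x'\pm\lambda]$. So the droplet of $w_p$ yields a $(k+1)$-patch. Continuing along the chain and applying \eqref{eq:patch} at the calm endpoint completes the proof of \eqref{eq:sand}.

For the last assertion, apply Lemma \ref{lem:local}(ii) from a base time, or from time $0$, with the threshold $\gamma_0$. The resulting constant and the bound for $|Z|$ depend only on $J_0$ and $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:png}]
Almost surely, no line of slope $\pm1$ through a point of $\Pi$ contains another point of $\Pi$, a jump point of $H_0$ on $\{\tau=0\}$, or $(\tau,y)$. By assumption no such line joins $(\tau,y)$ to a jump point. Hence $H_\sigma(\tau',y';P)$ is constant for $(\sigma,\tau',y',P)$ near $(1,\tau,y,\Pi)$. Together with Theorem \ref{thm:poisson}(ii) this gives
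\[
\lim_{\ka\to0}\liminf_{\eps\to0}\PP\big(H^-(\tau_\eps,y_\eps)=H^+(\tau_\eps,y_\eps)=H_1(\tau,y;\Pi_\eps)\big)=1 .
\]
Denote the common value by $k$, and let $(t,x)=(\tau_\eps L/c,y_\eps L)$. With probability tending to one, $|\z|\le\rho_\eps$ on the square of side $\ell^2$ centred at $(t,x)$. Then all points of $[t-\theta,t]\times[x\pm\lambda]$ are calm, so $|v-k|\le2\eta$ there by \eqref{eq:sand}. The second part of Lemma \ref{lem:local}(i), with the constant barriers $\pm\Lambda\rho_\eps/\mu$, gives $u(t,x)-k=o(1)$. The convergence in law follows by the continuous mapping theorem, and tightness follows from Proposition \ref{prop:sandwich}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

Let $T$ be a large integer and $S=TL/c$, so that $\nu_\eps S=2T$. Put
\[
\Delta=\sup_{t\le S,\,|x|\le S}|u(t,x)-\nu_\eps t|,\qquad \zeta(t,x)=e^{\Lambda(t-S)-S}\cosh x .
\]
Then $\zeta\le1$ on $[0,S]\times[-S,S]$ and $\zeta_t=\zeta_{xx}+(\Lambda-1)\zeta$. So an inequality $u\le u'+k+\zeta$ with $k\in\Z$ between two solutions with the same noise persists in time. The behaviour at spatial infinity causes no problem by Lemma \ref{lem:crude}.

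\smallskip\noindent\textbf{One period:}
By \eqref{eq:TW} and scaling, $H_\sigma(\tau T,yT;\Pi)/T\to2\sqrt\sigma\,\tau$ in probability as $T\to\infty$. Since $H_\sigma$ is monotone for $\preceq$, its values on a compact set are controlled by those on a finite grid. Proposition \ref{prop:sandwich} with small $\ka$ and Theorem \ref{thm:poisson}(ii) therefore give, for every $\delta'>0$,
\begin{equation}\label{eq:lln}
\lim_{T\to\infty}\limsup_{\eps\to0}\PP\Big(\sup_{t\le S,\,|x|\le(\Lambda+2)S}|u-\nu_\eps t|>\delta'T\Big)=0 .
\end{equation}

Let $p_j$ be the probability that $|u|\ge j(3T+\zeta)$ somewhere in $[0,S]\times\R$. We have $\zeta\ge\frac12e^{|x|-(\Lambda+1)S}$, so by Lemma \ref{lem:crude} the region $|x|\ge(\Lambda+2)S$ contributes $o(1)$ to $p_1$. Hence $p_1\to0$ in the iterated limit of \eqref{eq:lln}. At the first time at which $|u|=3T+\zeta$ somewhere, start a new solution $u'$ from $0$. From then on $|u|\le3T+\zeta+|u'|$. The noise after this stopping time is independent of the past, and $\zeta$ increases in $t$. Thus $p_{j+1}\le p_1p_j$, and
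\[
\PP\big(\Delta\ge2T+j(3T+1)\big)\le p_1^{\,j}.
\]
Combined with \eqref{eq:lln}, this shows that for every $\beta>0$ there is $T\ge\beta$ such that $\EE e^{\beta\Delta/T}\le2$ for all small $\eps$. Fix such a $T$ and put $\alpha=\beta/T\le1$.

\smallskip\noindent\textbf{Iteration:}
Let $N_0=1$ and
\[
N_i=\EE\exp\Big(\alpha\sup_{(i-1)S\le t\le iS,\ |x|\le S}(u-\nu_\eps t)\Big),\qquad
k_i=\Big\lceil\sup_{x\in\R}\big(u(iS,x)-2iT-\zeta(0,x)\big)\Big\rceil .
\]
Compare $u$ with the solution started from $0$ at time $iS$. The supremum in $N_{i+1}$ is then at most $k_i+1+\Delta_i$, where $\Delta_i$ is a copy of $\Delta$ independent of $\mathcal F_{iS}$. By spatial stationarity, for small $\eps$,
\[
\EE e^{\alpha k_i}\le eN_i\sum_{j\in\Z}\exp\Big(-\alpha\inf_{[2jS\pm S]}\zeta(0,\cdot)\Big)\le e(\Lambda+5)N_i .
\]
Hence $N_i\le C_*^{\,i}$ with $C_*=2e^2(\Lambda+5)$. The same argument applies to $\nu_\eps t-u$. Markov's inequality and the Borel--Cantelli lemma give
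\[
\limsup_{t\to\infty}\frac{|u(t,0)-\nu_\eps t|}{\nu_\eps t}\le\frac{\log C_*}{2\alpha T}=\frac{\log C_*}{2\beta}\quad\PP\text{-a.s.}
\]
Since $\beta$ is arbitrary and the law of $u$ is translation invariant, the theorem follows. \qed

\section{Applications}

\subsection{Reliability of the Theta Axon}

The theta neuron \cite{EK} is the canonical model of class I excitability. With diffusive coupling and additive noise in the phase it reads
\[
\partial_t\vartheta=\partial_{xx}\vartheta+(1-\cos\vartheta)+I(1+\cos\vartheta)+2\pi\sqrt{2\eps}\,\xi .
\]
For $-1<I<0$ the nonlinearity has two simple zeros per period and positive mean. If $\vartheta_0$ is the stable zero, $u=(\vartheta-\vartheta_0)/(2\pi)$ solves \eqref{eq:spde} and Assumption \ref{as:f} holds. Following \cite{SS2}, we detect spontaneous activity by integrating along a piece of the axon.

\begin{cor}
Let Assumption \ref{as:f} hold, and let $X=yL$ and $t=\tau L/c$ with fixed $y,\tau>0$.
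\begin{enumerate}
\item[(i)] If $u(0)=0$, then $X^{-1}\int_0^Xu(t,x)\,dx$ converges in law to a nonnegative random variable, which is positive with probability
\[
1-e^{-2y\tau-2\tau^2}=1-e^{-\Gamma_\eps(Xt+ct^2)}.
\]
\item[(ii)] If $u(0)=1_{(-\infty,0)}$, so that one action potential is launched at the origin, then
\[
\lim_{\delta\downarrow0}\lim_{\eps\to0}\PP\Big(u\big((1-\delta)X/c,X\big)<\tfrac12<u\big((1+\delta)X/c,X\big)\Big)=e^{-2y^2}=e^{-\Gamma_\eps X^2/c}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
(i) By the pointwise convergence and the tightness in Theorem \ref{thm:png}, the limit is $y^{-1}\int_0^yH(\tau,y')\,dy'$. Almost surely it vanishes exactly when $\Pi$ avoids the backward cone of $\{\tau\}\times[0,y]$, which has area $y\tau+\tau^2$.

(ii) We always have $H((1+\delta)y,y)\ge1$, whereas $H((1-\delta)y,y)=0$ exactly when $\Pi$ avoids a triangle of area $(1-\delta)^2y^2$.
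\end{proof}

In the limit process, the event in (ii) says that the evoked pulse reaches $X$ without being annihilated by a spontaneous one. This probability is Gaussian in the distance, with critical length $e^{(E_*/2+o(1))/\eps}$.

\subsection{The Driven Sine-Gordon Equation}

Consider
\[
\partial_t\vartheta=\partial_{xx}\vartheta+I-\sin\vartheta+\sqrt{2\Theta}\,\xi,\qquad0<I<1,
\]
at temperature $\Theta$. With $\vartheta_0=\arcsin I$, the function $u=(\vartheta-\vartheta_0)/(2\pi)$ solves \eqref{eq:spde} with $\eps=\Theta/(4\pi^2)$, and Assumption \ref{as:f} holds. The nucleation rate $\Gamma$ satisfies
\[
\lim_{\Theta\to0}\Theta\log\Gamma=-2\int_{\vartheta_0}^{\vartheta_1}\sqrt{2\big(\cos\vartheta_0-\cos\vartheta-I(\vartheta-\vartheta_0)\big)}\,d\vartheta,
\]
where $\vartheta_1$ is the first zero of the integrand above $\vartheta_0$. For every subcritical drive $I$, Theorem \ref{thm:png} justifies the ballistic kink gas of \cite{BL}, \cite{BBLT} as the low temperature limit. Theorem \ref{thm:rate} gives the mean velocity $(1+o(1))\,2\pi\sqrt{2c\Gamma}$ predicted there. Corollary \ref{cor:TW} confirms, within its time window, the fluctuation exponent $\frac13$ of \cite{KS}.

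\appendix
\section{Appendix}

We record the standard Gaussian estimates used above.

\begin{lem}\label{lem:gauss}
Let $\ell\to\infty$ with $\eps\log\ell\to0$. There is $\rho_\eps\to0$ such that the following holds for small $\eps$, uniformly over rectangles $\cQ\subset[0,\infty)\times\R$ with sides at most $\ell^2$.
\begin{enumerate}
\item[(i)] $\PP(\sup_\cQ|\z|\le\rho_\eps)\ge1-1/\ell$.
\item[(ii)] $\PP(\sup_\cQ|\z-\z[h]|\le\rho_\eps)\ge\frac12e^{-\cA(h)/\eps}$ for every control $h$.
\item[(iii)] For $A>0$, with probability at least $1-e^{-A/\eps}$ there is a control with $\cA(h)\le A$ and $\sup_\cQ|\z-\z[h]|\le\rho_\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $\eps^{-1/2}\z$ has bounded variance and is uniformly H\"older continuous in $L^2(\PP)$. So the supremum of $|\z|$ over a unit square exceeds $r$ with probability at most $Ce^{-r^2/(C\eps)}$. A union bound proves (i) with $\rho_\eps=C\sqrt{\eps\log\ell}$.

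The law of $\z$ on $C(\cQ;\R^2)$ is centred Gaussian, with Cameron--Martin unit ball $\mathcal H_1=\{\z[h]:\|h\|_{L^2}\le\sqrt{2\eps}\}$. Let $G$ be the closed ball of radius $\rho_\eps$ in the supremum norm, so that $\PP(\z\in G)\ge\frac12$. As $G$ is symmetric, the Cameron--Martin formula and Jensen's inequality give $\PP(\z\in\z[h]+G)\ge e^{-\cA(h)/\eps}\PP(\z\in G)$, which is (ii). Borell's inequality \cite{Bo} states that $\PP(\z\in G)\ge\frac12$ implies $\PP(\z\notin G+r\mathcal H_1)\le e^{-r^2/2}$. With $r=\sqrt{2A/\eps}$ this is (iii).
\end{proof}

\begin{lem}\label{lem:crude}
For $\eps\le1$, $S\ge1$ and $j\in\Z$,
\[
\EE\sup_{[0,S]\times[j,j+1]}\big(|u|+|Z|\big)\le\|u(0)\|_\infty+CS^2 .
\]
In particular, almost surely $u$ grows at most polynomially in $x$, locally uniformly in $t$.
\end{lem}

\begin{proof}
By the mild formulation, $|u|\le\|u(0)\|_\infty+t\|f\|_\infty+|\Psi|$, where $\Psi$ is the stochastic convolution. Its variance is at most $C\sqrt t$, and its increments have variance at most $C(|t-t'|^{1/2}+|x-x'|)$. By Kolmogorov's criterion, the expected supremum of $|\Psi|$ over a unit square in $[0,S+1]\times\R$ is at most $CS^{1/4}$. The same bound holds for $Z$, and we sum over the squares. The growth statement follows from the Borel--Cantelli lemma.
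\end{proof}

\end{document}
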